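# An $O(k^{10}\log k)$-Approximation Algorithm for Vertex-Connectivity Survivable Network Design

Claude

*Autonomous unpublished manuscript*

## Abstract

The vertex-connectivity Survivable Network Design problem (VC-SNDP) asks for a cheapest subgraph of an undirected $n$-vertex graph that contains $r(u,v)$ internally disjoint paths between every two vertices $u,v$. Let $k$ be the largest requirement. The best ratio known for this problem has been the $O(k^3\log n)$ of Chuzhoy and Khanna, and no ratio independent of $n$ was known even for $k=3$. We give a deterministic polynomial-time $O(k^{10}\log k)$-approximation algorithm. Thus VC-SNDP has a constant-factor approximation for every fixed $k$. The guarantee is relative to the set-pair relaxation, whose worst-case integrality gap is therefore $k^{\Theta(1)}$.

# 1 Introduction

An instance of the vertex-connectivity Survivable Network Design problem (VC-SNDP) consists of an undirected graph $G=(V,E)$, edge costs $c_e\ge 0$, and integer requirements $r(u,v)\geq 0$. A set of edges is feasible if it contains $r(u,v)$ internally vertex-disjoint $u$-$v$ paths for all $u,v$, and we seek a feasible set of least cost. We assume that $E$ itself is feasible. We write $n=|V|$, and we let $k\ge2$ be an upper bound on the requirements. A vertex that takes part in a positive requirement is a *terminal*.

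If the paths need only be edge-disjoint, Jain's algorithm [14] gives a 2-approximation. Fleischer, Jain and Williamson [10] obtained the same ratio for element connectivity, where the paths may share terminals, and for VC-SNDP with $k\le2$. For general $k$, Chuzhoy and Khanna [7] sample $O(k^3\log n)$ sets of terminals and solve an element-connectivity instance for each. Their $O(k^3\log n)$ ratio is, to our knowledge, still the best one known for every $k\geq 3$; see the recent account in [17]. The logarithm comes from a union bound over vertex cuts, and it remains when $k$ is a constant.

A polynomial dependence on $k$ cannot be avoided. Following the hardness results of Kortsarz et al. [15] and Chakraborty et al. [6], Minzer and Zheng [18] showed that for large $k$ a ratio of $k^{1/3-\epsilon}$ is NP-hard to achieve, under randomized reductions. The set-pair relaxation has integrality gap $\tilde\Omega(k^{1/3})$ [6]. Neither result forces any dependence on $n$ when $k$ is fixed.

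Ratios independent of $n$ are known for several special cases. Nutov [19] gave an $O(k^2)$-approximation for the single-source problem, and a ratio polynomial in $k$ when all pairs of terminals have requirement $k$. He also gave an $O(k\log^2k)$-approximation for augmenting a graph when any edge may be added at unit cost [20]. Belgi and Nutov [2] recently obtained a constant ratio for the $k$-connected spanning subgraph problem. For arbitrary pairs and costs, even the task of adding one path per pair to a graph that is already $k$-connected has best known ratio $O(k+\log n)$, due to Long, Mahabadi and Tarnawski [17].

**Our results:** We remove the dependence on $n$ for the general problem.

**Theorem 1** *VC-SNDP has a deterministic $O(k^{10}\log k)$-approximation algorithm whose running time is polynomial in the input size, for all $k$. The guarantee holds against the optimum of the set-pair relaxation.*

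Together with the lower bounds above, this shows that both the approximability of VC-SNDP in terms of $k$ and the integrality gap are $k^{\Theta(1)}$. We do not determine the exponent. In particular, the bound of [7] is still the better one when $k^7\log k$ is large compared with $\log n$.

The algorithm raises connectivity one unit at a time. It maintains a set of *leaders* that meets every remaining cut. Under a budget that doubles from phase to phase, each leader either covers the cuts that contain no other leader, or marks a set of edges of large fractional value. Two marks may lie on one edge only if their cuts cannot be uncrossed, apart from exceptions that we control. This limits the number of marks per edge. A leader that may not mark an edge instead uses a set of edges stored with an earlier mark, and this has the effect of merging two leaders. We bound both the marks and the merges by sampling terminals, as in [7]. The sample appears only in the analysis, so no union bound is needed.

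Several ingredients come from earlier work. Moving a random sample of vertices from the algorithm into the analysis is the device of Bodwin and Patel [4] for fault-tolerant spanners, and our counting arguments are relatives of Bollobás's set-pair inequality [5]. Augmenting in stages and charging purchases to merges go back to the primal-dual algorithms of [1, 21]. Doubling scales are used for Steiner forest in [3, 13]. Our halos are a variant of those in [9, 16, 19].

**Organization:** Section 2 derives Theorem 1 from a bound for unit-cost augmentation. Section 3 proves that bound, using a decomposition that is constructed in Section 4.

# 2 The Algorithm for VC-SNDP

A *set-pair* $A=(A^{in},A^{out})$ is an ordered pair of disjoint vertex sets. Its *boundary* $\Gamma(A)$ consists of all other vertices. It *separates* $(s,t)$ if $s\in A^{in}$ and $t\in A^{out}$. An edge *covers* $A$ if it has one endpoint in $A^{in}$ and the other in $A^{out}$. For a graph $H$, let $\psi_H(A)$ be $|\Gamma(A)|$ plus the number of edges of $H$ that cover $A$. By Menger's theorem, the maximum number of internally disjoint $s$-$t$ paths in $H$ is the minimum of $\psi_H(A)$ over the set-pairs separating $(s,t)$.

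The set-pair relaxation [12] minimizes $\sum_e c_ex_e$ over $x\in[0,1]^E$ subject to

$$\sum_{e\text{ covers }A}x_e\ \ge\ r(s,t)-|\Gamma(A)|\qquad\text{whenever $A$ separates $(s,t)$.}$$

Its constraints can be separated by maximum flow, so an optimal solution $x^*$ can be found in polynomial time. Let $\mathrm{LP}$ be its value. For a vector $x$ and an edge set $N$ we write $x(N)=\sum_{e\in N}x_e$.

Our algorithm starts with the edgeless graph $H$ on $V$ and runs stages $\ell=0,1,\dots,k-1$. Before stage $\ell$, every pair $(s,t)$ is $\min\{\ell,r(s,t)\}$-connected in $H$. The stage adds edges to $H$ so that all pairs with $r(s,t)>\ell$ become $(\ell+1)$-connected. Each stage is an instance of the following problem.

**Definition 2.1** *An* augmentation instance *consists of a graph $H$, an integer $0\le\ell<k$, a set $L$ of additional edges called* links, *and a set $\mathcal D$ of ordered pairs of distinct vertices. The set $\mathcal D$ is closed under reversal, and each of its pairs is at least $\ell$-connected in $H$. We let $T$ be the set of vertices occurring in $\mathcal D$.*

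*A set-pair $A$ is* tight *if it separates a pair of $\mathcal D$ and $\psi_H(A)=\ell$. A* cover *is a set of links that covers every tight set-pair. A* fractional cover *is a vector $x\ge0$ on $L$ that gives total value at least $1$ to the links covering each tight set-pair.*

Adding a cover to $H$ makes all pairs of $\mathcal D$ $(\ell+1)$-connected. The main work of the paper is the next theorem, proved in Sections 3 and 4.

**Theorem 2** *Given an augmentation instance and a fractional cover $x$, one can find in deterministic polynomial time a cover $F$ with $|F|=O(k^9\log k)\cdot(x(L)+|T|)$.*

We first extend it to arbitrary costs.

**Theorem 3** *Given an augmentation instance, link costs $c\ge0$ and a fractional cover $y\in[0,1]^L$, one can find in deterministic polynomial time a cover of cost $O(k^9\log k)\cdot\sum_ec_ey_e$.*

*Proof.* Let $Z=\sum_ec_ey_e$ and $m=|L|$, and let $H$ have $n$ vertices. If $Z=0$, return the support of $y$. Otherwise discard the links with $y_e<1/(2m)$. On the remaining links $2y$ is a fractional cover and $c_e\le2mZ$.

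Put $\epsilon=Z/(m+n)$. Replace each remaining link $e$ by a path of $\lfloor c_e/\epsilon\rfloor+1$ links, each with value $x=2y_e$. The new vertices are isolated in $H$. The new instance has polynomial size, and its total $x$-value is at most $2(Z/\epsilon+m)\le4(m+n)$.

Let $A$ be tight in the new instance. Its restriction $A_0$ to the old vertices satisfies $\ell\le\psi_H(A_0)\le\psi_H(A)=\ell$. So $A_0$ is tight and $\Gamma(A)$ contains no new vertex. If $e$ covers $A_0$, then some link on its path covers $A$. Hence $x$ is a fractional cover.

Apply Theorem 2 to obtain $F$, and return the old links whose whole path lies in $F$. Their cost is at most $\epsilon|F|=O(k^9\log k)\cdot Z$.

Suppose that they fail to cover an old tight set-pair $A_0$. We extend $A_0$ to the new vertices, one path at a time. If $e$ covers $A_0$, choose a link of its path outside $F$, and let the path change sides at that link. If $e$ has no endpoint in $A_0^{out}$, put the new vertices of its path on the inner side. In the remaining case $e$ has no endpoint in $A_0^{in}$, and we put them on the outer side. The result is a tight set-pair that $F$ does not cover, a contradiction. ∎

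In stage $\ell$ we take $L=E\setminus E(H)$ and $\mathcal D=\{(s,t):r(s,t)>\ell\}$. If a tight set-pair $A$ separates $(s,t)\in\mathcal D$, then $H$ has $\ell-|\Gamma(A)|$ edges covering $A$. So the links covering $A$ have $x^*$-value at least $r(s,t)-\ell\ge1$, and Theorem 3 applies with $y$ the restriction of $x^*$ to $L$. Summing over the $k$ stages gives the following corollary, which is Theorem 1.

**Corollary 1** *A feasible solution to VC-SNDP of cost $O(k^{10}\log k)\cdot\mathrm{LP}$ can be found in deterministic polynomial time.*

**Remark 1:** If all positive requirements equal $k$, then stage $\ell$ can use $y=x^*/(k-\ell)$, and the ratio becomes $O(k^9\log^2k)$.

**Remark 2:** The two bounds can be combined. Returning the cheaper of our solution and that of [7] gives a randomized algorithm with ratio $O(k^3\cdot\min\{\log n,\ k^7\log k\})$.

# 3 The Algorithm for Unit-Cost Augmentation

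In this section we prove Theorem 2. Fix an augmentation instance and a fractional cover $x$. For set-pairs $A,Y$ define $\bar A=(A^{out},A^{in})$ and

$$A\wedge Y=(A^{in}\cap Y^{in},\ A^{out}\cup Y^{out}),\qquad A\vee Y=(A^{in}\cup Y^{in},\ A^{out}\cap Y^{out}).$$

We write $A\le Y$ if $A\wedge Y=A$. The words "minimal", "least" and "greatest" refer to this order.

For $F\subseteq L$, a set-pair is *$F$-tight* if it is tight and no link of $F$ covers it. Equivalently, it separates a pair of $\mathcal D$ and has $\psi_{H+F}=\ell$. An *$F$-core* is a minimal $F$-tight set-pair.

The function $\psi=\psi_{H+F}$ satisfies $\psi(\bar A)=\psi(A)$ and the standard submodular inequality $\psi(A)+\psi(Y)\ge\psi(A\wedge Y)+\psi(A\vee Y)$. It is at least $\ell$ on every set-pair separating a pair of $\mathcal D$. Thus, for $F$-tight $A$ and $Y$:

- **(U1)** If $A\wedge Y$ and $A\vee Y$ each separate a pair of $\mathcal D$, then both are $F$-tight.
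- **(U2)** If $A\wedge\bar Y$ and $Y\wedge\bar A$ each separate a pair of $\mathcal D$, then both are $F$-tight.

Here (U2) is (U1) applied to $A$ and $\bar Y$.

**Definition 3.1** *A* cut *is a tight set-pair $A$ together with a pair $(s_A,t_A)\in\mathcal D$ that it separates. We call $s_A,t_A$ the terminals of the cut. Two cuts are* compatible *if neither has a terminal in the boundary of the other.*

**Theorem 4** *Let $M$ and $Y$ be compatible cuts, where $M$ is an $F$-core and $Y$ is $F$-tight. Then $M^{in}\subseteq Y^{in}$ or $M^{in}\subseteq Y^{out}$.*

*Proof.* Arrange the four intersections of a side of $M$ with a side of $Y$ in a $2\times2$ table. By compatibility, every terminal of the two cuts lies in a cell. So every row and every column contains such a terminal, and hence two diagonally opposite cells do.

After possibly replacing $Y$ by $\bar Y$, with its pair reversed, these cells are $M^{in}\cap Y^{in}$ and $M^{out}\cap Y^{out}$. The first contains $s_M$ or $s_Y$, so $M\wedge Y$ separates a pair of $\mathcal D$. The second contains $t_M$ or $t_Y$, so $M\vee Y$ does too. By (U1), $M\wedge Y$ is $F$-tight, and by minimality it equals $M$. ∎

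We will use the parameters

$$p=\frac1{2k},\qquad g=\frac3{p^2}=12k^2,\qquad\sigma=\frac{p^4}3,\qquad\Delta=\left\lceil\log_2\frac{8g}\sigma\right\rceil=O(\log k).$$

For the analysis only, let $S$ contain each vertex independently with probability $p$. If $X,X'$ are disjoint vertex sets and $|X'|\le2k-2$, then

$$\Pr[X\subseteq S\text{ and }X'\cap S=\emptyset]\ \ge\ p^{|X|}(1-p)^{2k-2}\ \ge\ p^{|X|}/3.\tag{1}$$

A cut *survives* if its terminals are in $S$ and its boundary misses $S$. Any two surviving cuts are compatible. Boundaries of cuts have at most $k-1$ vertices. So by (1), a cut survives with probability at least $p^2/3$, and two compatible cuts both survive with probability at least $\sigma$.

**Halos and routes:** The algorithm maintains the set $F$ of purchased links and a set $R$ of *leaders*, with the invariant that $A^{in}\cap R\ne\emptyset$ for every $F$-tight $A$. The *halo* of a leader $z$ is

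$$\mathcal H=\{A:\ A\text{ is $F$-tight and }A^{in}\cap R=\{z\}\}.$$

Once its halo is covered, $z$ can be removed from $R$.

An *arc* is a link with an orientation. A *route* for a family $\mathcal A$ of set-pairs is a sequence of arcs $(u_1,v_1),\dots,(u_q,v_q)$ such that every $A\in\mathcal A$ satisfies

$$u_1\in A^{in},\qquad v_q\in A^{out},\qquad\text{and}\qquad v_b\notin A^{out}\ \Rightarrow\ u_{b+1}\in A^{in}\quad(1\le b<q).$$

In particular, the last arc of the route whose tail is in $A^{in}$ covers $A$.

**Definition 3.2** *Let $\mathcal D_1,\mathcal D_2,\dots$ be at most $g$ pairwise disjoint subsets of $\mathcal D$, and let $\mathcal A_a$ consist of the members of $\mathcal H$ that separate a pair of $\mathcal D_a$. This is a* good decomposition *of $\mathcal H$ if $\bigcup_a\mathcal A_a=\mathcal H$ and, for every $a$ and every $N\subseteq L$, some route for $\mathcal A_a$ has at most $2x(N)$ arcs whose links are in $N$.*

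Section 4 shows that a good decomposition exists, and that it and the routes can be found in polynomial time. It also shows how to find a minimal member of $\mathcal H$ not covered by a given set of links.

**The algorithm:** Start with $F=\emptyset$ and $R=T$, and run phases $i=0,1,2,\dots$ until $R$ is empty. Let $R_i$ be the set of leaders at the start of phase $i$. In phase $i$, each leader of $R_i$ takes one *turn*.

During its turn a leader places *marks* on links. A mark $(M,B)$ consists of a cut $M$ and a set $B$ of links. It also records its phase and its *owner*, the leader that placed it. A mark is *visible* during a turn of phase $i$ if it was placed in an earlier turn, has not been erased, and has phase congruent to $i$ modulo $\Delta$.

The turn of $z$ begins by computing a good decomposition of its halo $\mathcal H$ and setting $N_a=\emptyset$ for all $a$. The families $\mathcal H$ and $\mathcal A_a$ stay fixed during the turn, even if $F$ grows. The turn is a sequence of *attempts*, each of which runs as follows.

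1. If $\sum_ax(N_a)>2^i$, end the turn. The leader $z$ stays in $R$ and its marks are kept.

2. For each $a$, find a route $Q_a$ for $\mathcal A_a$ with at most $2x(N_a)$ arcs in $N_a$. Let $P$ be the union over $a$ of the links of $Q_a$ that lie in $N_a$. Note that $|P|\le2\cdot2^i$.

3. If $|P|\ge4\cdot2^i$, add $P$ to $F$ and start a new attempt. This is a *large purchase*.

4. If $F\cup P$ covers $\mathcal H$, add $P$ to $F$, remove $z$ from $R$, erase the marks of this turn, and end the turn. This is a *final purchase*.

5. Take a minimal member $W$ of $\mathcal H$ not covered by $F\cup P$. Choose $a$ with $W\in\mathcal A_a$, and make $W$ a cut by choosing a pair of $\mathcal D_a$ that it separates. Let $e$ be the last arc of $Q_a$ with tail in $W^{in}$.

6. If no visible mark on the link of $e$ has a cut compatible with $W$, place the mark $(W,P\cup\{e\})$ on this link and add the link to $N_a$. Discard $P$ and start a new attempt.

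7. Otherwise, call a visible mark $(M,B)$ on an arc $f$ of $Q_a$ *eligible* if $M$ is compatible with $W$, and either $f=e$ or the owner of the mark is in $W^{in}$. Choose an eligible mark with $f$ as late in $Q_a$ as possible. Add $B$ to $P$ and return to line 3.

We call an execution of line 7 a *step*, with data $(W,a,f,M,h)$, where $h$ is the owner of the chosen mark. The arc $e$ carries an eligible mark, so $f$ is not earlier than $e$.

Two observations about line 5 will be used. First, $W$ is an $(F\cup P)$-core. Indeed, an $(F\cup P)$-tight set-pair $A\le W$ has a leader in $A^{in}$, which can only be $z$, so $A\in\mathcal H$. Second, $e$ covers $W$, so its link is not in $P$ and hence not in $N_a$.

It follows that a mark $(M,B)$ of phase $j$, placed on a link $e$ by $h$, has these properties: $e\in B$, $|B|\le4\cdot2^j$, $e$ covers $M$, and $h\in M^{in}$. Moreover, $M$ is an $(F\cup(B\setminus\{e\}))$-core for the set $F$ of that moment.

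**Theorem 5** *Consider a step of the leader $z$ with data $(W,a,f,M,h)$. Let $Y$ be a cut that is $(F\cup P)$-tight just after the step and is compatible with $M$.*

*(i) If $Y$ is compatible with $W$, then $Y^{in}$ contains both of $z,h$ or neither.*

*(ii) If $Y\in\mathcal A_a$ and $h\in Y^{in}$, then some arc of $Q_a$ after $f$ has its tail in $Y^{in}$.*

*Proof.* The set $F\cup P$ now contains the link sets for which $W$ and $M$ are cores, and it contains the link of $f$. By Theorem 4, $M^{in}$ lies within one side of $Y$.

For (i), Theorem 4 also puts $W^{in}$ within one side of $Y$. Since $z\in W^{in}$, we are done if $h\in W^{in}$. Otherwise $f=e$, so $f$ has an endpoint in $W^{in}$ and an endpoint in $M^{in}$. If these two sets were on opposite sides of $Y$, then $f$ would cover $Y$. Hence they are on the same side, and $h\in M^{in}$.

For (ii), we have $M^{in}\subseteq Y^{in}$, so $f$ has an endpoint in $Y^{in}$. As $f$ does not cover $Y$, its head is not in $Y^{out}$. By the definition of a route, $f$ is not the last arc, and the next arc has its tail in $Y^{in}$. ∎

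We show first that the algorithm is correct, and then bound its cost.

**Theorem 6** *The algorithm stops in polynomial time, and its output $F$ is a cover.*

*Proof.* After a step, $F\cup P$ covers the cut $W$ of that step. This is clear if $f=e$. Otherwise $h\in W^{in}$ and $f$ is later than $e$. If $W$ were still uncovered, Theorem 5(ii) with $Y=W$ would contradict the choice of $e$. Thus every step adds a new link to $F\cup P$, and an attempt has at most $|L|$ steps.

A large purchase follows at least one step, so it enlarges $F$. Every other attempt enlarges some $N_a$ or ends the turn. A turn therefore has at most $(g+1)|L|+1$ attempts. Once $2^i\ge g\,x(L)$, no turn can end in line 1, so $R$ is empty after that phase.

A leader is removed only when its halo is covered, so the invariant on $R$ holds throughout. When $R=\emptyset$, there is no $F$-tight set-pair. ∎

We compare both the fractional value and the size of $F$ with the quantity

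$$\Phi=\sum_{i\ge0}2^i|R_i|.$$

**Theorem 7** $\Phi\le|T|+576\,k^3\Delta\cdot x(L)$.

*Proof.* Fix a link and a residue modulo $\Delta$. Consider the kept marks on this link whose phases have this residue. We show that there are at most $288k^3$ of them.

Suppose that one turn contributes $w\geq1$ of these marks, and let $X$ be the number of them whose cuts survive. The turn marks the link at most once for each index $a$. So $w\le g$, and the $w$ cuts carry distinct ordered pairs, because the sets $\mathcal D_a$ are disjoint.

For each of these cuts, at most two of them, including itself, have the same set of terminals. Any other one adds at least one more terminal. Hence

$$\mathbf E[X]\ge wp^2/3,\qquad\mathbf E[X^2]\le w(2p^2+gp^3)\le8kwp^2.$$

By the Cauchy–Schwarz inequality,

$$\Pr[X>0]\ \ge\ \frac{\mathbf E[X]^2}{\mathbf E[X^2]}\ \ge\ \frac w{288k^3}.$$

Now take two of the marks that come from different turns. The earlier one was visible when the later one was placed, so by line 6 their cuts are incompatible and cannot both survive. The events $X>0$ for different turns are therefore disjoint, and the numbers $w$ sum to at most $288k^3$.

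Every link thus carries at most $288k^3\Delta$ kept marks. Each leader in $R_{i+1}$ ended its turn of phase $i$ in line 1, so the marks it kept in that turn have total $x$-value greater than $2^i$. It follows that $\sum_i2^i|R_{i+1}|\le288k^3\Delta\cdot x(L)$. Since $R_0=T$, the theorem follows. ∎

**Theorem 8** $|F|\le(4+48g/\sigma)\cdot\Phi=O(k^6)\cdot\Phi$.

*Proof.* A final purchase in phase $i$ has fewer than $4\cdot2^i$ links, and there are at most $|R_i|$ such purchases. Together they account for at most $4\Phi$ links. It remains to bound the large purchases.

Given $S$, call two vertices *$F$-equivalent* if every surviving $F$-tight cut has both or neither of them in its inner side. This is an equivalence relation, and it becomes coarser as $F$ grows. Let $\nu_j(F)$ be the number of its classes that meet $R_j$. The algorithm does not depend on $S$.

Fix a large purchase $P$, made by $z$ in phase $i$, and let $F$ be the set purchased before it. Put

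$$\gamma_j=\nu_j(F)-\nu_j(F\cup P)\ \ge\ 0.$$

Consider the steps of the attempt that produced $P$. Say that a step survives if both its cuts $W$ and $M$ survive. They are compatible, so this has probability at least $\sigma$.

Fix $S$, an index $a$ and a phase $j\le i$. List, in order of execution, the surviving steps that have index $a$ and use a mark of phase $j$. Let their data be $(W_b,a,f_b,M_b,h_b)$ for $b=1,\dots,q$, and put $h_0=z$. All of $h_0,\dots,h_q$ belong to $R_j$, and all the cuts $W_b,M_b$ are pairwise compatible. We claim that

$$h_0,\dots,h_{b-1}\in W_b^{in}\qquad\text{and}\qquad h_{b+1},\dots,h_q\notin W_b^{in}\qquad(1\le b\le q).\tag{2}$$

The cut $W_b$ is uncovered after all earlier steps, and $z\in W_b^{in}$. So the first assertion follows from Theorem 5(i).

For the second, let $b<b'$. Since $h_b\in W_{b'}^{in}$, Theorem 5(ii) gives an arc of $Q_a$ after $f_b$ with its tail in $W_{b'}^{in}$. The arc $f_{b'}$ is not earlier than the last arc with tail in $W_{b'}^{in}$, so it comes after $f_b$. If $h_{b'}$ were in $W_b^{in}$, the mark used in step $b'$ would have been eligible in step $b$. This contradicts the choice of $f_b$, and (2) is proved.

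Each $W_b$ is a surviving $F$-tight cut. By (2), no two of $h_0,h_2,h_4,\dots$ are $F$-equivalent. By Theorem 5(i), all of $h_0,\dots,h_q$ are $(F\cup P)$-equivalent. Therefore $\gamma_j\ge\lfloor q/2\rfloor$, and so $q\le2\gamma_j+1$.

When $j=i$ the additive term can be dropped. If $q\ge1$, then $h_1$ kept its marks earlier in this phase, so it is a current leader other than $z$. Hence $h_1\notin W_1^{in}$, and $h_0,h_1$ are not $F$-equivalent. This gives $\gamma_i\ge1$ and $q\le3\gamma_i$.

Let $n_j$ be the number of all steps of the attempt that use a mark of phase $j$. Summing over the at most $g$ indices $a$ and taking expectations, we get

$$\sigma n_i\le3g\,\mathbf E[\gamma_i],\qquad\sigma n_j\le3g\,\mathbf E[\gamma_j]+g\quad(j<i).$$

By the definition of visibility, $n_j=0$ for $i-\Delta<j<i$. So the quantity $\omega=\sum_j2^jn_j$ satisfies

$$\omega\ \le\ \frac{3g}\sigma\sum_j2^j\,\mathbf E[\gamma_j]+\frac g\sigma\,2^{i-\Delta+1}\ \le\ \frac{3g}\sigma\sum_j2^j\,\mathbf E[\gamma_j]+\frac{2^i}4.$$

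The attempt began with at most $2\cdot2^i$ links in $P$, and a step using a mark of phase $j$ added at most $4\cdot2^j$. Thus $4\cdot2^i\le|P|\le2\cdot2^i+4\omega$. This gives $2^i\le2\omega$ and $|P|\le8\omega$. The term $2^i/4$ above is therefore at most $\omega/2$, and

$$|P|\ \le\ \frac{48g}\sigma\sum_j2^j\,\mathbf E[\gamma_j].$$

For every $S$ and $j$, the number $\nu_j(F)$ starts at no more than $|R_j|$ and never increases. So the drops $\gamma_j$ over all large purchases sum to at most $|R_j|$. The large purchases thus contain at most $48g\Phi/\sigma$ links in total. ∎

Theorems 6, 7 and 8 together give Theorem 2, once good decompositions are available.

# 4 Finding a Good Decomposition

Fix $F$, a set $R$ that meets the inner side of every $F$-tight set-pair, and the halo $\mathcal H$ of some $z\in R$. For $d\in\mathcal D$, let $\mathcal H_d$ consist of the members of $\mathcal H$ that separate $d$. We ignore the pairs with $\mathcal H_d=\emptyset$. We use two facts about $A,Y\in\mathcal H$.

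- **(H1)** If $A\wedge Y$ and $A\vee Y$ each separate a pair of $\mathcal D$, then both are in $\mathcal H$. Indeed, they are $F$-tight by (U1), so each has a leader in its inner side, and this leader can only be $z$.
- **(H2)** The set-pairs $A\wedge\bar Y$ and $Y\wedge\bar A$ cannot both separate pairs of $\mathcal D$. Otherwise $A\wedge\bar Y$ is $F$-tight by (U2), although its inner side $A^{in}\cap Y^{out}$ contains no leader.

By (H1), $\mathcal H_d$ is closed under $\wedge$ and $\vee$. Let $C_d$ and $U_d$ be its least and greatest members.

These can be computed by maximum flow. Replace each vertex $v$ by copies $v',v''$, with an arc $v'\to v''$ of capacity 1 and an arc $v''\to v'$ of infinite capacity. Replace each edge $uv$ of $H+F$ by arcs $u''\to v'$ and $v''\to u'$ of capacity 1. The vertex sets of finite out-capacity correspond to set-pairs $A$: the set contains $v''$ iff $v\in A^{in}$, and it contains $v'$ iff $v\notin A^{out}$. Its out-capacity is $\psi_{H+F}(A)$.

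Separating $d$ and avoiding $R\setminus\{z\}$ amount to fixing the sides of certain copies. So $C_d$ and $U_d$ are the extreme minimum cuts of a flow problem. In the same way we can find the least member of $\mathcal H_d$ with a given vertex outside its outer side, or the least member not covered by a given set of links. A minimal one among the latter, over all $d$, serves as $W$ in line 5 of the algorithm.

**Theorem 9** *One can find in polynomial time at most $g$ pairwise disjoint sets $\mathcal D_a\subseteq\mathcal D$ such that the families $\mathcal A_a=\bigcup_{d\in\mathcal D_a}\mathcal H_d$ are nonempty, are closed under $\wedge$ and $\vee$, and have union $\mathcal H$.*

*Proof.* Throughout, $d=(s,t)$ and $d'=(s',t')$. Observe that

$$\mathcal H_{d'}\subseteq\mathcal H_d\quad\Longleftrightarrow\quad s\in C_{d'}^{in}\ \text{ and }\ t\in U_{d'}^{out}.\tag{3}$$

While this holds for two distinct remaining pairs, discard $d'$. The union of the families $\mathcal H_d$ does not change. On the pairs that remain, define

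$$d\preceq d'\quad\Longleftrightarrow\quad s\in C_{d'}^{in}\ \text{ and }\ t'\in U_d^{out}.$$

Suppose that $d\preceq d'$, $A\in\mathcal H_d$ and $Y\in\mathcal H_{d'}$. Then $s\in Y^{in}$ and $t'\in A^{out}$. So $A\wedge Y$ separates $d$ and $A\vee Y$ separates $d'$. By (H1),

$$A\wedge Y\in\mathcal H_d\qquad\text{and}\qquad A\vee Y\in\mathcal H_{d'}.\tag{4}$$

In particular $C_d\le C_{d'}$ and $U_d\le U_{d'}$, which shows that $\preceq$ is transitive. It is reflexive, and it is antisymmetric by (3). By (4), the union of the families $\mathcal H_d$ along a chain is closed under $\wedge$ and $\vee$.

Dilworth's theorem [8] states that a finite partial order whose antichains have size at most $g$ can be partitioned into at most $g$ chains. Such a partition can be found by bipartite matching. So it suffices to bound the antichains.

Call $d$ *selected* if $s,t\in S$ and $S$ misses $\Gamma(C_d)\cup\Gamma(U_d)$. By (1), this has probability at least $p^2/3=1/g$. We show that any two distinct selected pairs $d,d'$ are comparable.

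First, $s\in C_{d'}^{in}$ or $s'\in C_d^{in}$. Otherwise, since $s$ and $s'$ avoid the boundaries, $s\in C_{d'}^{out}$ and $s'\in C_d^{out}$. Then $C_d\wedge\bar C_{d'}$ separates $d$ and $C_{d'}\wedge\bar C_d$ separates $d'$, contrary to (H2).

Second, $t'\in U_d^{out}$ or $t\in U_{d'}^{out}$. Otherwise $t'\in U_d^{in}$ and $t\in U_{d'}^{in}$. Then $U_d\wedge\bar U_{d'}$ separates $(t',s')$ and $U_{d'}\wedge\bar U_d$ separates $(t,s)$, again contrary to (H2).

Of the four resulting combinations, two give $d\preceq d'$ or $d'\preceq d$. The other two give an inclusion as in (3), which we have excluded. So at most one member of an antichain is selected, and an antichain has at most $g$ members. ∎

It remains to find the routes. That a family closed under $\wedge$ and $\vee$ can be covered by a shortest path computation is standard (compare [11]). We include the proof because we need the order of the arcs.

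**Theorem 10** *Let $\mathcal A$ be one of the families of Theorem 9, and let $N\subseteq L$. One can find in polynomial time a route for $\mathcal A$ with at most $2x(N)$ arcs whose links are in $N$.*

*Proof.* Let $A_*$ be the least member of $\mathcal A$. Call an arc $f=(u,v)$ *initial* if $u\in A_*^{in}$, and *final* if $v\in A^{out}$ for all $A\in\mathcal A$. If $f$ is not final, let $A_f$ be the least member of $\mathcal A$ with $v\notin A_f^{out}$. Say that an arc *may follow* $f$ if its tail is in $A_f^{in}$. All these set-pairs are meets of set-pairs computed above for the individual families $\mathcal H_d$.

A sequence that starts with an initial arc, ends with a final arc, and in which each arc may follow its predecessor, is a route. Give an arc weight 1 if its link is in $N$, and weight 0 otherwise. Let $\lambda(f)$ be the least weight of a sequence that starts with an initial arc, obeys the rule for following, and ends with $f$. Let $\Lambda$ be the least value of $\lambda$ on a final arc. Both may a priori be infinite. A shortest path computation finds a route of weight $\Lambda$ if $\Lambda$ is finite, so it is enough to prove that $\Lambda\le2x(N)$.

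Let $\theta$ be an integer with $0\le\theta<\Lambda$. No arc with $\lambda(f)\le\theta$ is final, so we may define

$$A_\theta=A_*\vee\bigvee_{f:\ \lambda(f)\le\theta}A_f\ \in\ \mathcal A.$$

Consider an arc $f'$ with tail in $A_\theta^{in}$ and head in $A_\theta^{out}$. It is initial, or it may follow an arc $f$ with $\lambda(f)\le\theta$. So $\lambda(f')$ is at most $\theta$ plus the weight of $f'$.

On the other hand, $\lambda(f')>\theta$. Otherwise $A_\theta^{out}\subseteq A_{f'}^{out}$, and the latter set does not contain the head of $f'$. Hence $f'$ has weight 1 and $\lambda(f')=\theta+1$.

The sets of arcs leaving the various $A_\theta$ are therefore disjoint, and all their links are in $N$. Each of these sets has $x$-value at least 1, because $A_\theta$ is tight. Since each link gives two arcs, $\Lambda\le2x(N)$. ∎

Theorems 9 and 10 yield the following corollary, which completes the proof of Theorem 2 and hence of Theorem 1.

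**Corollary 2** *Every halo has a good decomposition. The decomposition and its routes can be found in deterministic polynomial time.*
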